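\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Q}{{\mathbb Q}}
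\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\an}{{\rm an}}
\newcommand{\itg}{{\rm int}}
\newcommand{\tw}{{\rm tw}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Proper base change]{Proper base change for the Betti moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli space of semi-simple local systems on a smooth quasi-projective complex variety, with torsion determinant and quasi-unipotent monodromies at infinity, is affine over a number ring. We prove that it nevertheless satisfies the proper base change theorem at every prime $\ell$, and that so does each of its irreducible components. In degree zero this says that every component has non-empty and connected reduction modulo every prime. Non-emptiness alone contains the weak integrality theorem of de Jong--Esnault and Simpson's integrality conjecture. The proof is Morse theory on the Berkovich analytification, for the energy of harmonic maps to buildings. We construct a proper Hitchin map on this space and, around each of its non-zero fibres, an analytic deformation which lowers the energy.
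\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth connected quasi-projective complex variety, and let $\bar X$ be a smooth projective compactification whose boundary $D_\infty$ has strict normal crossings. We are given a rank $r$, a rank one local system $\sL$ of finite order, and a quasi-unipotent conjugacy class $T_i\subset \GL_r$ for every component of $D_\infty$. Put $\Gamma=\pi_1(X(\C),x_0)$ and
$$\sM=\Spec \sO(\Hom(\Gamma,\GL_r))^{\GL_r}.$$
This scheme is of finite type over $\Z$ \cite{Ses77}. We write $M\subset \sM_{\bar \Q}$ for the closed subvariety of semi-simple local systems with determinant $\sL$ whose monodromies at infinity lie in the closures $\bar T_i$.

Fix a prime $\ell$, an embedding $\bar\Q\subset\bar\Q_\ell$, and a ring $\Lambda=\Z/n$ with $n$ prime to $\ell$.

\begin{thm}[Proper base change]\label{thm:main}
Let $Z$ be a union of irreducible components of $M$, and let $\sZ$ be its Zariski closure in $\sM_{\bar\Z_\ell}$. Then restriction is an isomorphism
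$$H^*(\sZ,\Lambda)\xrightarrow{\ \sim\ } H^*(\sZ_{\bar\F_\ell},\Lambda).$$
The same holds for the normalization of $\sZ$.
\end{thm}

No prime is excluded, and nothing is assumed about the singularities of $M$ or the reduction of $X$. For an arbitrary affine scheme the conclusion can fail in many ways. The special fibre of $\Spec\Z[1/\ell]$ is empty, that of $\{u^2-u=\ell v\}$ is disconnected, and that of $\{(\ell u-1)v=1\}$ has lost a class in $H^1$. The theorem says that no such loss at infinity occurs, in any degree, for a Betti moduli space.

We deduce it from an analytic statement. Let $Z^\an$ be the Berkovich analytification of $Z$ over $\C_\ell$. Let $Z^\itg\subset Z^\an$ be the affinoid domain on which all functions in $\sO(\sM)$ have absolute value $\le 1$. Its points are the local systems with bounded monodromy.

\begin{thm}\label{thm:an}
Let $Z$ be a union of irreducible components of $M$, or the normalization of such a union. Then $H^*(Z^\an,\Lambda)\to H^*(Z^\itg,\Lambda)$ is an isomorphism.
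\end{thm}

\begin{cor}[Specialization]\label{cor:sp}
The singular cohomology $H^*(Z(\C),\Lambda)$ is the cohomology of $\sZ_{\bar\F_\ell}$ with coefficients in the nearby cycles. If $\sZ$ is smooth over $\bar\Z_\ell$, it is $H^*(\sZ_{\bar\F_\ell},\Lambda)$.
\end{cor}

\begin{cor}[Degree zero]\label{cor:zero}
Let $Z$ be an irreducible component of $M$.
\begin{itemize}
\item[1)] For every $\ell$, the special fibres of $\sZ$ and of its normalization are non-empty and connected.
\item[2)] The $\bar\Z$-points of $\sM$ which lie on $Z$ are Zariski dense in $Z$.
\item[3)] An irreducible local system which is rigid among those with determinant $\sL$ and monodromies in the $T_i$ is integral.
\end{itemize}
\end{cor}

\medskip

Let us compare with earlier work. Statement 3) is Simpson's integrality conjecture \cite{Sim92}. It was proved by Corlette--Simpson in rank two \cite{CS08}, and by Esnault--Groechenig for cohomologically rigid local systems \cite{EG18}. Our starting point is the theorem of de Jong--Esnault \cite[Theorem~1.1]{dJE22}: if there is an irreducible complex local system, then there is one over $\bar\Z_\ell$ with the same rank, determinant and eigenvalues at infinity. They use companions, which give no control of the component or of the Jordan types, and in \cite[Section~7.2]{dJE22} they ask whether one can at least keep the dimension of the component. By 2), integral points exist on the component itself, inside any non-empty open subset. Density over a single number ring, which is stronger than 2), is known for ${\rm SL}_2$ \cite{CL25} and on curves \cite{OAI26}.

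All these results concern the existence of integral points. Theorem~\ref{thm:an} determines the cohomology of the space which they form. Outside an unspecified finite set of primes, Theorem~\ref{thm:main} is a case of Deligne's generic base change \cite{Del77}, so its content lies at the remaining primes. For Dolbeault moduli spaces of curves, specialization isomorphisms were obtained by de Cataldo--Zhang \cite{dCZ21} from a compactification built with the $\G_m$-action. There is no such action on the Betti side. An example in Section~\ref{sec:RQ} shows that 1) is an obstruction on fundamental groups which does not follow from 2).

\medskip

The model for the proof is the Morse theory of the energy on the complex points of $M$, due to Hitchin \cite{Hit87} and Simpson \cite{Sim92}. There the critical points are the variations of Hodge structure. We show that at a finite place there is no critical point of positive energy.

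A point of $M^\an$ is a local system $V$ over a non-archimedean field. It has a harmonic norm, by Gromov--Schoen \cite{GS92} and, in the generality we need, by Breiner--Dees--Mese \cite{BDM24}. The derivative of the norm is a multivalued holomorphic form $\lambda=\{\lambda_i\}$, as in \cite{Kat97}, \cite{Eys04}. We prove that $V\mapsto\lambda$ is a continuous and proper map $h$.

Given $\lambda\neq0$, we construct a circle-valued function $b=\{b_i\}$ on the spectral cover whose differential is roughly $\im\lambda$. Where $b_i\ne b_j$ there is a flow along which $\re(\lambda_i-\lambda_j)$ is positive. It kills the obstructions to decomposing $V$ according to the values of $b$. The resulting decomposition is unique and depends analytically on $V$, and it allows us to bend $V$ with a parameter $t\in\G_m$. On a whole neighbourhood of $h^{-1}(\lambda)$, bending preserves $h$ when $|t|=1$ and lowers the energy when $|t|$ is slightly smaller. Thus an annulus takes the place of the time interval of a gradient flow.

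The decomposition is inspired by the abelianization of Gaiotto--Moore--Neitzke \cite{GMN13}. The vanishing argument is of the kind used for the Novikov homology of a closed form without zeros. The local analysis of Section~\ref{ss:local} adapts the non-critical paths of Katzarkov--Noll--Pandit--Simpson \cite{KNPS15}. We use neither companions nor de Jong's conjecture.

\medskip

Section~\ref{sec:norms} treats harmonic norms, Section~\ref{sec:b} constructs $b$, and Section~\ref{sec:grad} constructs the decompositions. In Section~\ref{sec:hit} we study $h$ and the deformation near its fibres. The results stated above are proved in Section~\ref{sec:proof}. Section~\ref{sec:RQ} contains remarks and questions.

\section{Harmonic norms}\label{sec:norms}

\subsection{Conventions}
Cutting by general hyperplanes, or multiplying by a projective space, we may assume that $X$ is a surface. We fix a complete K\"ahler metric $\omega$ of Poincar\'e type on $X$. It has finite volume and dominates a metric on $\bar X$. Local systems on $X$ over a field are assumed quasi-unipotent at infinity.

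A valued extension $K$ of $\C_\ell$ is {\it large} if it is algebraically closed and spherically complete, with $|K^\times|=\R_{>0}$. Every complete extension embeds in a large one, and two extensions of a given complete field embed in a common one. From now on $K$ is large.

Any two ultrametric norms $N,N'$ on $K^r$ have a common orthogonal basis $v_j$. We call the numbers $\log (N'(v_j)/N(v_j))$ the {\it exponents} of $(N,N')$. The sum $d_k(N,N')$ of the $k$ largest ones is the logarithm of the operator norm of the identity of $\bigwedge^kK^r$. The Euclidean length of the vector of exponents is a distance. It makes the set of norms the product of $\R$ and a complete Euclidean building, whose apartments are given by bases \cite{Par00}. Passing to the graded space of a filtration does not increase this distance. A direct sum decomposition is orthogonal if and only if its projectors have norm $\le1$.

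\subsection{Spectral data}\label{ss:spec}
Let $B$ be the set of polynomials
$$\lambda=T^r+a_1T^{r-1}+\dots+a_r,\qquad a_m\in H^0(\bar X,\Sym^m\Omega^1_{\bar X}(\log D_\infty)),$$
which at each point of $\bar X$ are products of factors $T-\xi$, with $\xi$ a logarithmic covector whose residues vanish. It is a closed subset of a finite dimensional vector space, stable under scaling the roots. If $z$ is a local equation of a component of $D_\infty$, then
\begin{equation}\label{eq:res}
\text{the coefficient of } dz/z \text{ in a root is } O(|z|^{1/r}),
\end{equation}
uniformly on compact subsets of $B$. In particular the roots are bounded with respect to $\omega$.

Let $X_\lambda\subset X$ be the Zariski open set on which the number of distinct roots is maximal. The distinct roots form a covering $\Sigma\to X_\lambda$. Locally they are holomorphic forms $\lambda_i$, with multiplicities $m_i$. The function
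$$E(\lambda)=\int_X\sum_i m_i|\re\lambda_i|^2$$
is continuous on $B$, homogeneous, and positive away from the point $0=T^r$. So it is proper.

Let $\pi:\hat X\to\bar X$ be an equivariant resolution of a finite Galois cover, with group $G$, which splits $\Sigma$ and is unramified over $X_\lambda$. The $\lambda_i$ become sections of $\pi^*\Omega^1_{\bar X}(\log D_\infty)$, permuted by $G$. By \eqref{eq:res} they are holomorphic forms on $\hat X$, and they restrict to zero on the curves contracted by $\pi$. In particular they are closed.

\begin{defn}
A norm on a $K$-local system $V$ is a locally Lipschitz family of norms $\|\cdot\|_y$ on its stalks. A $\lambda$-splitting over a ball in $X_\lambda$ is a flat decomposition $V=\bigoplus V_i$, orthogonal at every point, such that $d\log\|v\|=\re\lambda_i$ for each non-zero flat section $v$ of $V_i$. The ranks of the $V_i$ are arbitrary.

A norm on a local system on $X$ is harmonic of type $\lambda$ if, outside a closed set of Hausdorff dimension $\le2$, it locally has $\lambda$-splittings with ${\rm rank}\,V_i=m_i$.
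\end{defn}

A norm is an equivariant map from the universal cover to the space of norms, so it has an energy. The energy of a harmonic norm of type $\lambda$ is $E(\lambda)$. Exterior powers of harmonic norms are harmonic.

\subsection{Local structure}\label{ss:local}

\begin{lem}\label{lem:path}
Consider a harmonic norm of type $\lambda$ and a straight segment $y(\tau)$, $0\le\tau\le1$, in a chart of $X$. Evaluate the real parts of the $r$ roots on $\dot y(\tau)$, and call the results $s_1(\tau)\ge\dots\ge s_r(\tau)$. Then
$$d_k(\|\cdot\|_{y(0)},\|\cdot\|_{y(1)})\le\int_0^1(s_1+\dots+s_k)\,d\tau.$$
Equality holds if $k=r$, or if $s_k>s_{k+1}$ along the whole segment.
\end{lem}

\begin{proof}
Almost all translates of the segment avoid a given set of dimension $\le 2$. By continuity we may therefore assume that the norm is split near each of its points. Subdivide it so that any two consecutive steps lie in the domain of one splitting. The inequality, and the case $k=r$, follow at once.

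Suppose $s_k>s_{k+1}$. Pass to $\bigwedge^kV$ and rescale the norms at the subdivision points so that every step has operator norm $1$. Reduce the closed unit balls modulo the open ones. Each step becomes a map of rank one over the residue field. The composite of two consecutive steps is non-zero, as one sees in their common splitting. A chain of rank one maps with this property has non-zero composite. So the total operator norm is $1$.
\end{proof}

In particular, harmonic norms whose types lie in a compact subset of $B$ are uniformly Lipschitz.

\begin{lem}\label{lem:block}
Let $\lambda\in B$ and $y_0\in X_\lambda$. There is a ball $O$ around $y_0$ with the following property. For $\lambda'$ close to $\lambda$, let $\mu_i$ be the sum of the $m_i$ roots of $\lambda'$ which are close to $\lambda_i$. Then every harmonic norm of type $\lambda'$ has over $O$ a flat orthogonal decomposition into blocks $V_i$ of rank $m_i$, such that $d\log\|\det V_i\|=\re\mu_i$ and
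$$\Big|\log\frac{\|v\|_y}{\|v\|_{y_0}}-\re\int_{y_0}^y\lambda_i\Big|\le\delta(\lambda')\qquad(0\ne v\in V_i,\ y\in O).$$
Here $\delta(\lambda)=0$, and $\delta(\lambda')\to0$ as $\lambda'\to\lambda$. In particular, harmonic norms of type $\lambda$ are split around every point of $X_\lambda$, over balls which depend only on $\lambda$.
\end{lem}

\begin{proof}
In a chart, choose a short vector $u$ on which the $\re\lambda_i(y_0)$ take distinct values, numbered in decreasing order. Put $y_\pm=y_0\pm u$. Let $k$ be of the form $m_1+\dots+m_i$. For $y$ close to $y_0$ and $\lambda'$ close to $\lambda$, the equality in Lemma~\ref{lem:path} applies to the three segments joining $y_-,y,y_+$. The forms $\mu_i$ are holomorphic and closed, so
$$d_k(y_-,y)+d_k(y,y_+)=d_k(y_-,y_+).$$
Take a basis $v_1,\dots,v_r$ which is orthogonal at $y_-$ and at $y_+$, with decreasing exponents. Put $w=v_1\wedge\dots\wedge v_k$ and $w'=v_{k+1}\wedge\dots\wedge v_r$. Between any two points, $\log\|w\|$ increases by at most $d_k$ and $\log\|w'\|$ by at least $d_r-d_k$. Both bounds are attained from $y_-$ to $y_+$, hence also from $y_-$ to $y$. Therefore $\|w\|_y\|w'\|_y=\|w\wedge w'\|_y$, which means that the two corresponding subspaces are orthogonal at $y$.

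So the spans $V_i$ of the successive groups of $m_i$ basis vectors are orthogonal, and their determinants have the stated norms. Moreover $V_i$ carries the $i$-th group of exponents from $y_-$ to $y$. Combining the equalities of Lemma~\ref{lem:path} at $k$ with the inequalities at $k\pm1$, we see that these exponents lie between the integrals of the smallest and the largest $s_j$ of the $i$-th group. This gives the estimate.
\end{proof}

\begin{lem}\label{lem:psh}
Let $V,V'$ have harmonic norms, let $P\subset\bar X$ be open and connected, and let $\phi:V'\to V$ be a non-zero flat map over $P\cap X$. Then $\log\|\phi\|$ extends to a plurisubharmonic function on $P$. If $P=\bar X$ it is constant.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:block}, off a curve it is locally a maximum of finitely many pluriharmonic functions. It is continuous on $P\cap X$, and locally bounded on $P$ by Lemma~\ref{lem:path} and \eqref{eq:res}.
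\end{proof}

\subsection{Existence and uniqueness}
Fix a finite symmetric set of generators of $\Gamma$.

\begin{lem}\label{lem:lip}
Suppose that the generators act with operator norm $\le C$ for some norm $N$ on $V_{x_0}$. Then $V$ has a norm whose energy is bounded in terms of $C$ and $r$.
\end{lem}

\begin{proof}
Take the barycentric subdivision of a smooth triangulation of $(\bar X,D_\infty)$. The universal cover of $X$ completes to a simplicial complex with finitely many $\Gamma$-orbits of simplices. The stabilizer of a vertex is generated by at most two commuting loops around $D_\infty$. By Cayley--Hamilton, its image lies in the $\sO_K$-span of the monomials of degree $<r$ in each of them. So the supremum of the translates of $N$ under the stabilizer is a fixed norm at bounded distance from $N$. Assign these norms to representatives of the orbits of vertices, and extend equivariantly by geodesic coning. The result is Lipschitz for a metric on $\bar X$, with bounded constant.
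\end{proof}

We use the following theorem on harmonic maps. Let $\Gamma$ act on a complete Euclidean building. Assume that there is an equivariant map of finite energy, and that the sets of points on which the generators have bounded displacement are bounded. Then there is a locally Lipschitz equivariant map of least energy \cite[Section~2.1]{KSc97}. Outside a closed set of Hausdorff codimension $\ge2$ it locally takes values in an apartment, and there it is pluriharmonic \cite[Theorems~1.1 and 1.3]{BDM24}.

\begin{prop}\label{prop:type}
Let $V$ be a $K$-local system on $X$, with semi-simplification $V^{ss}$.
\begin{itemize}
\item[1)] $V^{ss}$ has a harmonic norm. Its type $\lambda(V)$ is independent of the norm.
\item[2)] If $V$ has a harmonic norm, then its type is $\lambda(V)$.
\item[3)] Every norm on $V$ has energy at least $E(\lambda(V))$.
\end{itemize}
\end{prop}

\begin{proof}
Let $V$ be irreducible. The theorem just quoted applies by Lemma~\ref{lem:lip} and Burnside's theorem. On the factor $\R$ we use the harmonic form on $\bar X$ which represents $\log|\det V|$. We obtain a norm of least energy. Near a regular point it has an orthogonal flat basis with $\log\|v_j\|=\re f_j$, where the $f_j$ are holomorphic.

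The coefficients of $\prod(T-df_j)$ are well defined, holomorphic and locally bounded. They extend to $X$, since the singular set has zero $3$-dimensional measure. Near a smooth point $\{z=0\}$ of $D_\infty$, write a root as $u\,dz+v\,dw$. Finiteness of the energy and the mean value inequality give $zu\to0$ and $v=O(|\log|z||)$. So the coefficients extend logarithmically, the roots have zero residues, and Hartogs' theorem takes care of the crossing points. Thus the norm is harmonic. For a semi-simple system we take the direct sum.

Now let $\phi:V'\hookrightarrow V$ be an injection between systems with harmonic norms of types $\lambda',\lambda$. By Lemma~\ref{lem:psh} all the $\|\bigwedge^k\phi\|$ are constant. Near a point $y\in X_\lambda\cap X_{\lambda'}$, write $\phi$ as a matrix in orthogonal bases adapted to splittings. The logarithm of the operator norm of a non-zero entry is pluriharmonic. For an entry which is largest at $y$, this function has a maximum at $y$, so it is constant. The row and the column of this entry therefore belong to the same root. Clear them using the entry as pivot. The elementary transformations involved are isometries near $y$. The exterior powers of the remaining block again have constant norms, so we can continue.

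We conclude that $\phi(V')$ is spanned by part of a splitting basis of $V$, with the roots of $\lambda'$. Hence $\lambda'$ divides $\lambda$, and the quotient norm on $V/V'$ is harmonic of type $\lambda/\lambda'$. By induction, the type of any harmonic norm on $V$ is the product of the types of the minimizing norms on its Jordan--H\"older factors. This proves 1) and 2). For 3), pass to the graded norm of a Jordan--H\"older filtration.
\end{proof}

\section{A circle-valued function on the spectral cover}\label{sec:b}

In this section and the next we fix $\lambda\in B$ with $\lambda\neq0$ and $\sum m_i\lambda_i=0$.

\begin{prop}\label{prop:b}
There are a model $\hat X$ as in Section~\ref{ss:spec}, a dense Zariski open set $X^\circ\subset X_\lambda$, an exhaustion of $X^\circ$ by compact manifolds with boundary $Y$, and a map $b:\Sigma|_{X^\circ}\to\R/\Z$ with the following properties.
\begin{itemize}
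\item[1)] The branches $b_i$ extend to subanalytic $C^2$ maps on $\hat X$ which are locally constant on the fibres of $\pi$, and $\sum m_ib_i=0$.
\item[2)] The number $\gamma=\int_X\sum m_i\,db_i\wedge *\re\lambda_i$ is positive.
\item[3)] For each $Y$, the open set
$$U=\{(y,i,j)\in\Sigma\times_Y\Sigma\ :\ b_i(y)\neq b_j(y)\}$$
carries a continuous semiflow $\varphi_\tau$, defined for all $\tau\ge0$, along whose orbits $\re(\lambda_i-\lambda_j)=d\tau$.
\end{itemize}
\end{prop}

Up to a positive constant, $*\re\lambda_i=\im\lambda_i\wedge\omega$. This is a closed current on $\hat X$, so $\gamma$ depends only on the cohomology classes of the $db_i$.

If the $\im\lambda_i$ had integral periods we would like to take their primitives for the $b_i$. Step 2 below corrects the periods. Step 3 is needed to keep the flow from leaving $Y$.

\begin{proof}
{\it Step 1: normal forms.} Choose $X^\circ$ so that $D=\pi^{-1}(\bar X\setminus X^\circ)$ is a strict normal crossings divisor and $\pi$ is a covering over $X^\circ$. For $i\ne j$ and $p\in D$, let $f$ be the primitive of $\lambda_i-\lambda_j$ vanishing at $p$. The germ $D\cup\{f=0\}$ has normal crossings for all but finitely many $p$, and this property survives blowing up points. After blowing up $G$-orbits we may assume that it holds for all $p,i,j$.

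Recall that $df$ has no zero off $D$. So at a node $f=z_1^{m}z_2^{m'}\cdot$unit. At a smooth point, in coordinates $(z,w)$ with $D=\{z=0\}$, we have
$$f=z^mg,\qquad\text{with } g(p)\ne0\ \text{ or }\ \partial_wg(p)\neq0.$$
In all cases $df$ is a monomial times a logarithmic form $\vartheta$ with $\vartheta(p)\ne0$. Let $D_{ij}$ be the union of the components of $D$ on which $\lambda_i-\lambda_j$ restricts to zero. It contains all the nodes, and a smooth point lies on it exactly when $m\ge1$.

Blow up all nodes once more, so that the two components through a node lie in different $G$-orbits. Let $\rho=\prod\|s_k\|^{2a_k}$ be a $G$-invariant real analytic function, where the $s_k$ define the components of $D$ and the $a_k$ are positive integers. Call $p\in D$ {\it transverse} for $(i,j)$ if the logarithmic forms $\vartheta$ and $\partial\log\rho$ are independent at $p$. For a general choice of the $a_k$, all nodes are transverse. So are the smooth points with $g(p)=0$, and these include all points outside $D_{ij}$. The non-transverse points thus form a compact set $D'_{ij}\subset D_{ij}$ of smooth points of $D$, at which $g\neq0$. Put $D'=\bigcup D'_{ij}$. We shall take $Y=\{\rho\ge\eta\}/G$ for small $\eta$.

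\medskip
{\it Step 2: rational periods.} The $\lambda_i$ are closed and vanish on the fibres of $\pi$. So for $y\in\bar X$ they have unique primitives near $\pi^{-1}(y)$ which vanish on this fibre. Close enough to the fibre, the $i$-th and $j$-th primitives agree on $D_{ij}$. Cover $\bar X$ by finitely many balls $O_a$ over which such primitives $f_{a,i}$ exist. After shrinking, the locally constant functions $f_{a,i}-f_{a',i}$ take finitely many values. Let $S\subset\C$ be their $\Q$-span.

Let $\chi_a$ be a subordinate partition of unity. Here and below, cutoff functions are subanalytic and $C^2$. For a $\Q$-linear map $q:S\to\R$ put
$$b_{a,i}=\im f_{a,i}+\sum_{a'}\chi_{a'}\cdot(q-\im)(f_{a,i}-f_{a',i}).$$
Then $b_{a,i}-b_{a',i}=q(f_{a,i}-f_{a',i})$, so the $db_{a,i}$ glue. For $q=\im+\epsilon\re$ they represent the class of $\im\lambda_i+\epsilon\re\lambda_i$, and $\gamma=\epsilon E(\lambda)$. Hence there is a $q$ with rational values, as close to $\im$ as we wish, for which $\gamma>0$. With a common denominator $N$ we obtain maps $b_i:\hat X\to\R/N^{-1}\Z$. We multiply them by $N$ at the end of the proof.

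For a pair $i\ne j$ write $\alpha=\re(\lambda_i-\lambda_j)$ and $\beta=b_i-b_j$, and call $\{\beta=0\}$ the {\it wall}. On a neighbourhood of $D_{ij}$ which does not depend on $q$, we have $\beta=\im f$, with $f$ the primitive vanishing on $D_{ij}$. Elsewhere $d\beta$ is uniformly close to $\im(\lambda_i-\lambda_j)$. So, for $q$ close enough to $\im$, the following hold at the points of the wall outside $D$:
\begin{itemize}
\item[(a)] $\alpha$ and $d\beta$ are independent;
\item[(b)] near a transverse point of $D$, the forms $\alpha,d\beta,d\rho$ are independent.
\end{itemize}
We now fix $q$ and $N$.

\medskip
{\it Step 3: correction near $D'$.} Cover $D'$ by a finite $G$-stable family of charts $(z_c,w_c)$ in which $D=\{z_c=0\}$. Choose, equivariantly, cutoff functions $\chi^0_c\ge0$ in these charts whose sum is $\le1$, and is $1$ near $D'$. Put $\chi_c=\chi_c^0\,\psi(|z_c|/\delta)$, where $\psi$ is a cutoff equal to $1$ near $0$ and to $0$ on $[1,\infty)$. In each chart let $v_c$ be the multiple of $z_c\partial_{z_c}$ for which $v_c\log\rho$ is the constant $a_k$ attached to $\{z_c=0\}$. The multiplier is $1+O(|z_c|)$. Add to $b_i$ the function
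$$\sum_c\chi_c\im\big(v_cf_i+f_i(0,w_c)-f_i\big),$$
where $f_i$ is any local primitive of $\lambda_i$. This function vanishes on $D$. Both steps are equivariant and linear in the primitives, so 1) and 2) hold.

In the following estimates, each error term holds together with its first derivatives in the frame $z\partial_z,\partial_w$ and its conjugate. The first derivatives of the $\chi_c$ in this frame are bounded independently of $\delta$. Along a component not contained in $D_{ij}$, the correction to $\beta$ is $O(|z|^2)$. Along a component of $D_{ij}$ we now have
$$\beta=\kappa\im f+O(|z|^{m+1}),\qquad\kappa=1+(m-1)\textstyle\sum\chi_c\ge1.$$
Take $\delta$ so small that the right-hand side has absolute value $<1/N$ on the support of the correction. There, on the wall, $\im f=O(|z|^{m+1})$, and so
$$d\beta=\kappa\,d\im f+O(|z|^{m+1}),$$
while $df$ has size $|z|^m$. Fix a neighbourhood of $D'_{ij}$ on which $\sum\chi_c^0=1$ and $|g|$ is bounded below. For small $\delta$, property (a) persists, and so does (b) at the points of $D$ outside this neighbourhood. We fix such a $\delta$.

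Let $\Theta$ be the real vector field with $(1,0)$-part $\sqrt{-1}\sum\chi_cv_c$. It is tangent to the level sets of $\rho$. In the chosen neighbourhood of $D'_{ij}$, close to $D$, we have $\sum\chi_c=1$ and $\beta=\im\sum\chi_cv_cf$. Therefore
\begin{equation}\label{eq:theta}
\alpha(\Theta)=-\beta,\qquad \Theta\beta=m^2\re f+O(|z|^{m+1}).
\end{equation}
The first identity is exact, and it is the purpose of the correction.

\medskip
{\it Step 4: the flow.} Let $\eta$ be small. We look for a $C^1$ vector field $\xi$ on $U$ such that $\alpha(\xi)=1$, such that $\xi\rho\ge0$ near $\{\rho=\eta\}$, and such that $\xi|\beta|\ge0$ near the wall. Each forward orbit then stays in a compact subset of $U$, which gives 3). The conditions are convex. So it suffices to construct $\xi$, off the wall, near each point of the compact set $\{\rho\ge\eta\}$.

At an interior point we use $\alpha\ne0$ and (a). At a boundary point outside the chosen neighbourhood of $D'_{ij}$, we use the independence of $\alpha$ and $d\rho$, and (b) if the point is on the wall.

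At the other boundary points \eqref{eq:theta} holds. Off the wall take $\xi=-\Theta/\beta$. On the wall, $|\re f|$ has size $|z|^m$. If $\re f<0$, the same $\xi$ works nearby, because $\beta\cdot\xi\beta=-\Theta\beta>0$. If $\re f>0$, consider the radial field $\partial/\partial\log|z|$. On it $\alpha$ is positive of size $|z|^m$, the form $d\log\rho$ is positive, and $d\beta$ is $O(|z|^{m+1})$. By \eqref{eq:theta}, adding $O(|z|)$ times $\Theta$ makes $d\beta$ vanish and preserves the two signs. We then normalize so that $\alpha(\xi)=1$.
\end{proof}

\section{Gradings and twists}\label{sec:grad}

\subsection{The canonical grading}
Let $\sB$ be the direct image of the constant sheaf $\Z$ under $\Sigma|_{X^\circ}\to X^\circ$. Let $\sA\subset\sB$ be the sheaf of subrings of functions which take the same value on $(y,i)$ and $(y,j)$ whenever $b_i(y)=b_j(y)$. Its stalk at $y$ is the ring of functions on the finite set $\{b_i(y)\}\subset\R/\Z$. Since $b$ is subanalytic, $\sA$ is constructible for a finite triangulation of $\bar X$.

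\begin{defn}
A grading of a local system $V$ on $X$ is a homomorphism of sheaves of rings $e:\sA\to\sE nd(V)|_{X^\circ}$.
\end{defn}

Thus each stalk of $V$ is decomposed according to the values of $b$, and the summands merge when the values collide.

Let $\sC_\lambda$ be the category of $K$-local systems $V$ on $X$, of any rank, such that every root of $\lambda(V)$ is a root of $\lambda$. It is closed under subquotients and extensions. Fix one of the sets $Y$.

Every $V\in\sC_\lambda$ has, near $Y$, a norm which locally admits $\lambda$-splittings. For irreducible $V$ this is Lemma~\ref{lem:block}. For an extension of $V''$ by $V'$, choose flat sections of $V\to V''$ on a finite cover of a compact neighbourhood of $Y$. If the norm of $V'$ is multiplied by a small enough constant, the differences of these sections have norm $\le1$, and the local direct sum norms glue.

Fix such a norm. Let $\sE^0$ be the restriction to $Y$ of the sheaf of flat endomorphisms of norm $\le1$. For $a>0$ let $\sE^a\subset\sE^0$ be the ideal of those of norm $<e^{-a}$.

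Take splittings over finitely many balls, such that smaller concentric balls still cover $Y$. Let $p_i,p'_i$ be the projectors of two of them, and let $i\ne j$. On the overlap, $p'_ip_j$ has norm $\le1$. If it is non-zero, the logarithm of its norm has differential $\re(\lambda_i-\lambda_j)$, which has no zero. So on the smaller balls its norm is $<e^{-\epsilon}$, for some $\epsilon>0$ {\it depending only on the balls}. The local projectors therefore glue to a homomorphism
$$\bar e:\sB\to\sE^0/\sE^\epsilon.$$
A grading over $Y$ is {\it adapted} to the norm if it has values in $\sE^0$ and reduces to $\bar e|_\sA$ for some $\epsilon>0$. This does not depend on the splittings.

\begin{lem}\label{lem:van}
Let $V,V'\in\sC_\lambda$ have norms as above, and let $\epsilon$ work for both. For $a\in\R$, let $\sH^a$ be the sheaf on $Y$ of flat maps $V\to V'$ of norm $<e^{-a}$. Put $\sN=\sH^a/\sH^{a+\epsilon}$ and $\sI=\ker(\sA\otimes\sA\to\sA)$. Then
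$$\Ext^n_{\sA\otimes\sA}(\sI,\sN)=0\quad\text{for all } n.$$
\end{lem}

\begin{proof}
Through $\bar e$, the sheaf $\sN$ is a $\sB\otimes\sB$-module. So it is the direct image of a sheaf $\sN'$ on $\Sigma\times_Y\Sigma$. The ideal $\sI$ is flat, since its stalks are direct summands. Its extension of scalars to $\sB\otimes\sB$ corresponds to the extension by zero of $\Z_U$. The group in the statement is therefore $H^n(U,\sN')$.

Near $(y,i,j)$, splittings identify $\sN'$ with the sheaf of flat maps $V_j\to V'_i$ of norm $<e^{-a}$, modulo those of norm $<e^{-a-\epsilon}$. Changes of splitting act by flat maps. Flat transport backwards along the semiflow for a time $\tau$ multiplies norms by $e^{-\tau}$. It thus defines a morphism $\varphi^{-1}\sN'\to{\rm pr}^{-1}\sN'$ on $U\times[0,\epsilon]$. This morphism is the identity at $\tau=0$ and zero at $\tau=\epsilon$. By homotopy invariance, the identity of $H^n(U,\sN')$ is zero.
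\end{proof}

\begin{prop}\label{prop:grad}
Every $V\in\sC_\lambda$ has a unique grading which is adapted, over every $Y$, to every norm as above. Every morphism in $\sC_\lambda$ commutes with these gradings, and they are compatible with extension of $K$.
\end{prop}

We call it the {\it canonical} grading. The proof shows that it reduces to $\bar e$ modulo $\sE^\epsilon$ for the $\epsilon$ determined by the balls.

\begin{proof}
Work over $Y$, with a fixed norm. Suppose that $\bar e|_\sA$ has been lifted to $\sA\to\sE^0/\sE^a$, with $a\ge\epsilon$. Pulling back $\sE^0/\sE^{a+\epsilon}$ gives a square zero extension of sheaves of rings
$$0\to\sN\to\sA'\to\sA\to0,\qquad\sN=\sE^a/\sE^{a+\epsilon}.$$
It splits on stalks, since orthogonal idempotents lift. So, with $\sI'=\ker(\sA'\otimes\sA'\to\sA')$, the conormal sequence of bimodules
$$0\to\sN\to\sA\otimes_{\sA'}\sI'\otimes_{\sA'}\sA\to\sI\to0$$
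is exact. It splits by Lemma~\ref{lem:van} with $n=1$. A retraction is a derivation $\sA'\to\sN$ which is the identity on $\sN$, and its kernel is a subring mapping isomorphically to $\sA$. This gives a lift to $\sE^0/\sE^{a+\epsilon}$.

On a small connected open set, the norms at the various points are uniformly equivalent. So there the successive lifts of a section of $\sA$ define a Cauchy sequence of constant endomorphisms. Their limits form an adapted grading.

Let $e,e'$ be adapted gradings of $V,V'$, and let $\phi:V\to V'$ be flat. The map $f\mapsto e'(f)\phi-\phi e(f)$ is a derivation of $\sA$. As $Y$ is compact, it has values in some $\sH^a$. Derivations from $\sA$ to $\sH^a/\sH^{a+\epsilon}$ vanish by Lemma~\ref{lem:van} with $n=0$. Repeating this, we find that the derivation is zero. Taking $\phi={\rm id}$ shows that the grading is unique and independent of the norm. Hence the gradings over the various $Y$ glue, and the remaining assertions follow.
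\end{proof}

\subsection{Twists}\label{ss:twist}
By Proposition~\ref{prop:b} 1), we can cover $\bar X$ by finitely many balls $P_a$ such that over a neighbourhood of $\bar P_a$ the $b_i$ omit the class of some $c_a\in\R$. Let $b^{(a)}$ be the lift of $b$ with values in $(c_a,c_a+1)$. The differences
$$n_{aa'}=b^{(a)}-b^{(a')}$$
are bounded sections of $\sA$ and form a cocycle.

Let $(V,e)$ be a graded local system over any commutative ring, and let $t$ be a unit. Write $e_{aa'}^\nu$ for the image under $e$ of the characteristic function of $\{n_{aa'}=\nu\}$. These flat idempotents extend to $P_a\cap P_{a'}\cap X$, because removing a complex curve does not disconnect an open set. Glue $V|_{P_a\cap X}$ to $V|_{P_{a'}\cap X}$ by the automorphism $\sum_\nu t^\nu e^\nu_{aa'}$. We obtain a local system $V_t$ on $X$, the {\it twist} of $V$, with $V_1=V$.

Locally on $\bar X$ the twist is isomorphic to $V$. So it has the same monodromies at infinity. Suppose that the summand of $V_y$ indexed by $c$ has rank $\sum_{b_i(y)=c}m_i$, as holds for the canonical grading when $\lambda(V)=\lambda$. Then $\det V_t\cong\det V$. Indeed $\sum m_ib_i^{(a)}$ is a constant integer, so the determinant of the gluing cocycle is a coboundary.

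\subsection{An \'etale chart}\label{ss:chart}
From now on schemes are over $\C_\ell$. Let $R\subset\Hom(\Gamma,\GL_r)$ be the closed subscheme defined by $\sL$ and the $\bar T_i$. Nilpotents do not affect the theorems, so we take $M=R/\!/\GL_r$.

Let $\tilde R$ be the scheme of points of $R$ together with a grading having the ranks just specified. Since $\sA$ is constructible, a grading consists of finitely many idempotent matrices subject to closed conditions. So $\tilde R$ is affine of finite type. Put $\tilde M=\tilde R/\!/\GL_r$. Twisting is $\GL_r$-equivariant and induces a morphism
$$\tw:\G_m\times\tilde M\to M,$$
which at $t=1$ is the projection. Let $\tilde M^\circ\subset\tilde M$ be the largest open subset which is \'etale over $M$ and over which $\tilde R\to\tilde M\times_MR$ is an isomorphism.

\begin{prop}\label{prop:et}
Let $V\in R(K)$ satisfy $\lambda(V)=\lambda$, and let $e$ be its canonical grading. The image of $(V,e)$ in $\tilde M(K)$ depends only on $V^{ss}$, and lies in $\tilde M^\circ$.
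\end{prop}

\begin{proof}
By functoriality, $e$ preserves a Jordan--H\"older filtration and induces the canonical grading on $V^{ss}$. This gives the first assertion. We may now assume that $V$ is semi-simple.

We claim that $\tilde R\to R$ is \'etale at $(V,e)$. A deformation of $V$ over an Artinian local $K$-algebra $A$ is an iterated extension of $V$, so it lies in $\sC_\lambda$. Its canonical grading is $A$-linear, lifts $e$, and is functorial in $A$. Thus the map of formal completions has a section. A tangent vector to the fibre is a derivation $\sA\to\sE nd(V)$. By constructibility it is bounded over each $Y$, so it vanishes as in the proof of Proposition~\ref{prop:grad}. A map of formal completions which is unramified and has a section is an isomorphism.

The orbit of $V$ is closed. By functoriality $(V,e)$ has the same stabilizer as $V$. So its orbit is a section over the orbit of $V$, and is closed as well. These are the hypotheses of Luna's fundamental lemma, in the form \cite[Theorem~3.14]{AHR19}. Its conclusion is that the two conditions defining $\tilde M^\circ$ hold near the image of $(V,e)$. They descend from $K$ to $\C_\ell$.
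\end{proof}

\section{The Hitchin map on the Berkovich space}\label{sec:hit}

\subsection{Continuity and properness}
A point $x\in M^\an$ is represented by a semi-simple local system $V$ over a large field. We put $h(x)=\lambda(V)\in B$ and $E(x)=E(h(x))$. Harmonic norms remain harmonic after extension of the field, so $h$ is well defined. As $\det V$ has finite order, Lemma~\ref{lem:psh} shows that the roots of $h(x)$ have sum zero.

We use the following {\it limit construction}. Let $(x_n)$ be a family in $M^\an$ with bounded energy, and fix an ultrafilter on its index set. Put $\lambda=\lim h(x_n)$. Represent $x_n$ by a semi-simple $V_n$ over $K_n$. Choose a harmonic norm on $V_n$ and an orthonormal frame at $x_0$.

The bounded families in $\prod K_n$, modulo those whose absolute values tend to zero, form a large field $K_\infty$. The norms are uniformly Lipschitz. So the same operation gives a framed local system $V_\infty\in R(K_\infty)$ with a norm, and $V_n\to V_\infty$ in $R^\an$. By Lemma~\ref{lem:block}, the block decompositions of the $V_n$ converge to $\lambda$-splittings of $V_\infty$. Hence the limit norm is harmonic of type $\lambda$. Although $V_\infty$ need not be semi-simple, Proposition~\ref{prop:type} 2) gives $\lambda(V_\infty)=\lambda$. Thus $\lim x_n$ exists, and
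\begin{equation}\label{eq:lim}
h(\lim x_n)=\lim h(x_n).
\end{equation}

\begin{prop}\label{prop:h}
The map $h:M^\an\to B$ is continuous and proper, and $h^{-1}(0)=M^\itg$.
\end{prop}

\begin{proof}
In view of \eqref{eq:lim}, the first two assertions follow once $E$ is locally bounded on $M^\an$. The graded ring of conjugation invariants over $\Z$ of a tuple of matrices is finitely generated \cite{Ses77}. So on a neighbourhood of a given point there is $C\ge1$ such that every such invariant of degree $d$, evaluated on the generators of $\Gamma$, has absolute value $\le C^d$.

Divide the generators by a scalar of absolute value $C$. All words in them then have eigenvalues in $\sO_K$. On an irreducible summand the words span the matrix algebra and have traces in $\sO_K$. They are therefore bounded, as the trace form is non-degenerate. Taking the supremum of the translates of a norm by these words, we get a norm for which the original generators have operator norm $\le C$. Now apply Lemma~\ref{lem:lip} and Proposition~\ref{prop:type} 3).

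At a point of $M^\itg$ we may take $C=1$. The norm is then $\Gamma$-invariant, and $h=0$. Conversely, a harmonic norm of type $0$ is flat, and its unit ball is a $\Gamma$-stable lattice.
\end{proof}

\subsection{The deformation near a fibre}

\begin{prop}\label{prop:flow}
Let $\lambda\neq0$ lie in the image of $h$. There are an open neighbourhood $B'$ of $\lambda$, numbers $\gamma,s_0>0$, and an analytic morphism
$$\Phi:\G_m^\an\times h^{-1}(B')\to M^\an$$
with $\Phi(1,x)=x$, such that for every point $(t,x)$ with values in a large field
\begin{itemize}
\item[1)] $h(\Phi(t,x))=h(x)$ if $|t|=1$;
\item[2)] $E(\Phi(t,x))\le E(x)+\gamma\log|t|$ if $-s_0\le\log|t|\le0$.
\end{itemize}
Moreover $\Phi$ preserves each irreducible component of $M$ and lifts to its normalization.
\end{prop}

\begin{proof}
We apply Sections~\ref{sec:b} and~\ref{sec:grad} to $\lambda$. The number $\gamma$ is that of Proposition~\ref{prop:b}. Let $F$ be the compact set $h^{-1}(\lambda)$.

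\medskip
{\it Step 1: a section near $F$.} Proposition~\ref{prop:et} lifts every $K$-point of $F$ to $\tilde M^\circ$, compatibly with field extensions. This defines a map of sets $\sigma:F\to(\tilde M^\circ)^\an$.

The extension of completed residue fields at $\sigma(x)$ over $x$ is finite and separable. It is trivial. Indeed, by amalgamating fields one sees that every $K$-point centred at $\sigma(x)$ is the canonical lift of its image in $M$. So the larger field has only one embedding into $K$ over the smaller one. It follows that the \'etale map $(\tilde M^\circ)^\an\to M^\an$ is a local isomorphism at $\sigma(x)$ \cite[Theorem~3.4.1]{Ber93}.

Next, $\sigma$ is continuous. Apply the limit construction to a family in $F$. The idempotents of the canonical gradings have norm $\le1$, so the gradings converge to a grading of $V_\infty$. Over a given $Y$, all the $V_n$ are split on the same balls, by Lemma~\ref{lem:block}. So their gradings are adapted with the same $\epsilon$, and the limit grading is adapted. It is therefore canonical, and $\lim\sigma(x_n)=\sigma(\lim x_n)$ by Proposition~\ref{prop:et}.

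A local isomorphism of Hausdorff spaces which is injective on a compact set is injective on a neighbourhood of it. So $\sigma$ extends to an analytic section over a neighbourhood of $F$. By properness we may take this neighbourhood to be $h^{-1}(B')$. We put
$$\Phi(t,x)=\tw(t,\sigma(x)).$$

Let $Z$ be an irreducible component of $M$. Every irreducible component $\tilde Z$ of $\tilde M^\circ\times_MZ$ dominates $Z$. The set $\tw(\G_m\times\tilde Z)$ is irreducible and contains a dense subset of $Z$, so it lies in $Z$. If $Z$ is replaced by its normalization, the source becomes normal, and the dominant morphism $\tw$ lifts uniquely. At $t=1$ the lift is the projection. This proves the last assertion.

\medskip
{\it Step 2: orthogonality.} By the definition of $\tilde M^\circ$, the section $\sigma$ equips each framed local system $V$ over $h^{-1}(B')$ with a grading $e$. Its matrix entries are analytic functions on an open subset of $R^\an$, and over $F$ it is the canonical grading. For $h(x)\ne\lambda$ we know nothing yet about its relation to the harmonic norm.

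Choose smaller balls $P'_a\Subset P_a$ which still cover $\bar X$. Take $Y$ so large that every point of each $P'_a\cap P'_{a'}$ is the centre of a holomorphic disc in $P_a\cap P_{a'}$ with boundary in $Y$. This is possible by compactness, since discs can be translated. Cover $Y$ by finitely many compact sets, each contained in a ball of Lemma~\ref{lem:block}.

We claim that, after shrinking $B'$, the following holds for every semi-simple $V$ over $h^{-1}(B')$ with a harmonic norm and block projectors $p_i$:
\begin{equation}\label{eq:close}
\Big\|\,e^\nu_{aa'}-\sum_{n_{aa'}(y,i)=\nu}p_i\,\Big\|_y<1\qquad\text{for } y\in Y\cap\bar P_a\cap\bar P_{a'}.
\end{equation}
Otherwise there are counterexamples $(V_n,y_n)$ with $h(x_n)\to\lambda$. Apply the limit construction. The entries of the gradings are analytic on an affinoid neighbourhood of the limit point in $R^\an$. So the gradings converge to the canonical grading of $V_\infty$. The block projectors converge to those of a splitting. As the canonical grading is adapted, \eqref{eq:close} holds for $V_\infty$ at $\lim y_n$. By the uniform Lipschitz bound it then holds for almost all $(V_n,y_n)$, a contradiction.

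By \eqref{eq:close}, we have $\|e^\nu_{aa'}\|\le1$ over $Y$. Lemma~\ref{lem:psh} and the maximum principle on the discs extend this inequality to all of $P'_a\cap P'_{a'}\cap X$. So for $|t|=1$ the gluing maps of $V_t$ on the cover $\{P_a'\}$ are isometries. Then $V_t$ has a norm which is locally isometric to that of $V$. This norm is harmonic of the same type, and 1) follows from Proposition~\ref{prop:type} 2).

\medskip
{\it Step 3: the energy.} Let $\psi_a$ be a smooth partition of unity on $\bar X$ subordinate to the $P'_a$. Put $w^{(a)}=\sum_{a'}\psi_{a'}n_{aa'}$, so that $w^{(a)}-w^{(a')}=n_{aa'}$. The forms $dw^{(a)}_i$ glue to forms $dw_i$ which are bounded with respect to $\omega$. They are cohomologous to the $db_i$ on $\hat X$, since $w^{(a)}=b^{(a)}-\sum\psi_{a'}b^{(a')}$.

Near a point of $P'_a\cap X$, the operators $e(n_{aa'})$ which occur in $w^{(a)}$ commute. By Step 2 their joint eigenspaces $V^\nu$ are orthogonal. On $V^\nu$, the expression $w^{(a)}$ is a real function $w^\nu$. Put $s=\log|t|$ and multiply the norm on $V^\nu$ by $e^{sw^\nu}$. The resulting norms glue to a norm on $V_t$, whose energy is
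$$E(x)+2s\int_X\sum_\nu\big\langle d\log\|\det V^\nu\|,dw^\nu\big\rangle+s^2\int_X\sum_\nu{\rm rank}(V^\nu)\,|dw^\nu|^2.$$
Both integrands are bounded, uniformly in $x$ and independently of $Y$.

Near a point of $Y$, inequality \eqref{eq:close} provides a flat isometry which carries each $V^\nu$ to the corresponding sum of blocks. By Lemma~\ref{lem:block}, the first integrand equals $\sum_i\langle\re\mu_i,dw_i\rangle$ there. As $h(x)\to\lambda$, it converges uniformly on $Y$ to $\sum m_i\langle\re\lambda_i,dw_i\rangle$, whose integral over $X$ is $\gamma$. So if $X\setminus Y$ has small volume, and $B'$ is then taken small, the first integral is at least $3\gamma/4$. For small $s_0$ and $-s_0\le s\le 0$ the energy is at most $E(x)+\gamma s$. We conclude by Proposition~\ref{prop:type} 3).
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:an}}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:an}}
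The composite $Z^\an\to M^\an\to B$ is proper. We still call it $h$, and we write $Z(O)=h^{-1}(O)$. Let $\sF$ be the derived direct image of $\Lambda$ from the \'etale site of $Z^\an$ to the topological space $B$. Thus $R\Gamma(O,\sF)=R\Gamma(Z(O),\Lambda)$ for open $O\subset B$. We claim that
\begin{equation}\label{eq:morse}
(R\Gamma_{\{E\ge c\}}\sF)_\lambda=0\qquad\text{whenever } E(\lambda)=c>0.
\end{equation}
Write $O_{<c}=O\cap\{E<c\}$. The cohomology of this stalk is the colimit of the groups $H^*(Z(O),Z(O_{<c});\Lambda)$ over the neighbourhoods $O$ of $\lambda$. The image of $h$ is closed, so we may assume that $\lambda$ lies in it.

Let $\Phi$ be the morphism on $Z$ given by Proposition~\ref{prop:flow}, and let $O\subset B'$. By 1), it maps the compact set $\{|t|=1\}\times h^{-1}(\lambda)$ into $Z(O)$. Hence there are $t_1\in\C_\ell$ with $e^{-s_0}\le|t_1|<1$ and a neighbourhood $O'\subset O$ of $\lambda$ such that
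$$\Phi(A\times Z(O'))\subset Z(O),\qquad A=\{|t_1|\le|t|\le1\}.$$
Shrink $O'$ so that $E+\gamma\log|t_1|<c$ on it. By 2), $\Phi$ is a map of pairs
$$\big(A\times Z(O'),\,A\times Z(O'_{<c})\big)\longrightarrow\big(Z(O),\,Z(O_{<c})\big).$$
At $t=1$ it is the inclusion. At $t=t_1$ its whole image lies in $Z(O_{<c})$, so it induces zero on relative cohomology.

The two sections $t=1$ and $t=t_1$ induce the same map on relative cohomology. Indeed, for any analytic space $T$ over $\C_\ell$, the derived direct image of $\Lambda$ under $A\times T\to T$ is the constant complex $R\Gamma(A,\Lambda)=\Lambda\oplus\Lambda[-1]$. This follows from base change for compact morphisms and invariance under extension of the algebraically closed ground field \cite[Theorems~5.3.1 and 7.6.1]{Ber93}, and uses that $n$ is prime to $\ell$. Both sections give the projection to the first summand. So the transition map from $O$ to $O'$ is zero, which proves \eqref{eq:morse}.

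Put $\sG=RE_*\sF$, a complex on $\R$. As $E$ is proper, \eqref{eq:morse} gives $(R\Gamma_{[c,\infty)}\sG)_c=0$ for all $c>0$. Under this condition the non-characteristic deformation lemma \cite[Proposition~2.7.2]{KS90} says that $R\Gamma(\R,\sG)\to R\Gamma((-\infty,c),\sG)$ is an isomorphism for all $c>0$. In other words,
$$H^*(Z^\an,\Lambda)\xrightarrow{\ \sim\ }H^*(\{E<c\},\Lambda).$$
By Proposition~\ref{prop:h}, the sets $\{E<c\}$ form a fundamental system of neighbourhoods of the affinoid domain $Z^\itg$. The colimit of their cohomology groups is $H^*(Z^\itg,\Lambda)$ \cite[Section~4.3]{Ber93}. The theorem follows. \qed

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:sp}}
Let $j$ and $i$ be the inclusions of the generic and the special fibre of $\sZ$. We have $H^*(Z_{\bar\Q_\ell},\Lambda)=H^*(Z^\an,\Lambda)$ by \cite[Section~7.5]{Ber93}. The scheme $\sZ$ is defined over a finite extension of $\Z_\ell$, and $Z^\itg$ is the geometric generic fibre of its formal completion. By the comparison theorem for nearby cycles \cite[Sections~4 and~5]{Ber94},
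$$H^*(\sZ_{\bar\F_\ell},i^*Rj_*\Lambda)=H^*(Z^\itg,\Lambda).$$
So Theorem~\ref{thm:an} says that $R\Gamma(\sZ,Rj_*\Lambda)\to R\Gamma(\sZ_{\bar\F_\ell},i^*Rj_*\Lambda)$ is an isomorphism. Together with Artin's comparison theorem and the local acyclicity of smooth morphisms, this is Corollary~\ref{cor:sp}.

The fibre of this map is $R\Gamma(\sZ,j_!\Lambda)$, which is therefore zero. It is also the fibre of $R\Gamma(\sZ,\Lambda)\to R\Gamma(\sZ_{\bar\F_\ell},\Lambda)$. This proves Theorem~\ref{thm:main} for $\sZ$. The same argument applies to any finite $\sZ$-scheme, defined over a finite extension of $\Z_\ell$, whose generic fibre is the normalization of $Z$. The normalization of $\sZ$ is a filtered limit of such schemes. \qed

\subsection{Proof of Corollary~\ref{cor:zero}}
The scheme $\sZ$ and its normalization are irreducible, so their $H^0$ is $\Lambda$. This gives 1). A flat scheme of finite presentation over $\bar\Z_\ell$ with non-empty special fibre has a $\bar\Z_\ell$-point. So $Z$ has integral points at every finite place of $\bar\Q$. By Rumely's local-global principle \cite{Rum86}, \cite{MB89}, an irreducible variety with this property has a Zariski dense set of $\bar\Z$-points. This is 2). Finally, irreducibility and the condition that the monodromies lie in the $T_i$ are open conditions on $M$. So a rigid local system is an irreducible component of $M$, and by 2) its traces are algebraic integers. \qed

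\section{Remarks and Questions}\label{sec:RQ}

\subsection{An obstruction beyond integrality}
Let $A=\Z[u,v]/(u^2-u-\ell v)$ and $r\ge4$. The Steinberg group $\Gamma=\St_r(A)$ is finitely presented \cite{KM99}. Its standard representation defines a morphism from $\Spec A$ to its character scheme. This is a closed immersion, as $x_{12}(a)x_{21}(1)$ has trace $r+a$.

The generic fibre, an affine line, is an irreducible component of the character variety. Indeed the standard representation of $\St_r(\Z)$ is locally rigid, so a nearby representation of $\Gamma$ may be assumed standard on $\St_r(\Z)$. The image of $x_{ij}(a)$ then commutes with the elementary matrices $E_{kl}$ for $k\ne j$, $l\neq i$, $k\ne l$. So it is a scalar multiple of some $1+cE_{ij}$. The commutator relations force the scalar to be $1$ and $a\mapsto c$ to be a ring homomorphism.

On this component even the $\Z$-points are Zariski dense. Its reduction modulo $\ell$, however, is a disjoint union of two lines. By Corollary~\ref{cor:zero} 1), $\Gamma$ is not the fundamental group of a smooth projective variety.

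\subsection{The hypotheses}
The condition $\sum m_i\lambda_i=0$ served only to make the twist preserve the determinant. So the theorems hold as well if the determinant is not prescribed. The coefficients must be prime to $\ell$: already for a torus, $H^1(-,\Z/\ell)$ is finite over $\bar\Z_\ell$ and infinite on the special fibre.

\subsection{Questions}
The method does not say whether rigid local systems are of geometric origin, and it does not bound the degrees of the integral points. It also gives only deformations which are local over $B$, and we do not know how to glue them.

\begin{question}
Is there a continuous action of the multiplicative monoid $[0,1]$ on $M^\an$ which scales $h$ and retracts $M^\an$ onto $M^\itg$?
\end{question}

We used algebraicity to reduce to surfaces, where the normal forms of Section~\ref{sec:b} are available.

\begin{question}
Does Theorem~\ref{thm:main} hold for compact K\"ahler manifolds, and for moduli spaces of Stokes data?
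\end{question}

\end{document}
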